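\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\rR}{\mathrm{R}}
\newcommand{\tpi}{\widetilde{\pi}}
\newcommand{\half}{\tfrac12}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\GL}{GL}
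\DeclareMathOperator{\U}{U}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The ratios conjecture and pair correlation for $\GL_n$]{The ratios conjecture with long denominators and the pair correlation of zeros for $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assume the generalized Riemann hypothesis and fix $n\geq5$. For a family of cusp forms on $\GL_n$ over $\Q$ whose conductor is a fixed multiple of a large prime $q$, we prove the two-over-two ratios conjecture with a power saving, the denominators being replaced by M\"obius polynomials of length up to $q^{n/4-1-\varepsilon}$. We deduce Montgomery's pair correlation conjecture for this family in the range $|\alpha|<n/4-1$, with all the lower order terms predicted by Bogomolny and Keating.
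\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

In 1973, Montgomery \cite{Mo} conjectured that the form factor of the zeros of the Riemann zeta function is $\min(|\alpha|,1)$ away from $\alpha=0$, and proved this for $|\alpha|<1$ under the Riemann hypothesis. His theorem was extended to automorphic $L$-functions by Rudnick and Sarnak \cite{RS}, and his conjecture to families by Katz and Sarnak \cite{KS}. Bogomolny and Keating \cite{BK} predicted the lower order terms, which are arithmetic. Conrey and Snaith \cite{CS} derived their formula from the ratios conjecture of Farmer \cite{Fa} and Conrey--Farmer--Zirnbauer \cite{CFZ}.

The range $|\alpha|<1$ only involves diagonal terms. The plateau $|\alpha|>1$ is much harder to reach. Under the generalized Riemann hypothesis (GRH), the main term is known for $|\alpha|<2$ for Dirichlet $L$-functions on average over the modulus. This is due to \"Ozl\"uk \cite{Oz}, and for primitive characters to Chandee, Lee, Liu and Radziwi\l\l\ \cite{CLLR}, who use the asymptotic large sieve of \cite{CIS}. We know of no published asymptotic formula beyond $|\alpha|=2$ for a family over a number field. For the related one-level density, the support $(-4,4)$ was reached under GRH in \cite{BCL}; see also \cite{CLM}.

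For cusp forms on $\GL_n$, the Kuznetsov formula gives an optimal large sieve for Dirichlet polynomials shorter than the level \cite{Bl}. Low-lying zeros are studied by related means in \cite{Ja}, and upper bounds for longer polynomials can be found in \cite{PT}. Orthogonality fails for general polynomials which are longer than the conductor: some of them are negligible by the functional equation, and others are too large \cite{IL}.

We show that orthogonality persists far beyond the conductor for M\"obius polynomials. Under GRH, this gives the conjectures of Montgomery and of Bogomolny and Keating on any prescribed bounded range of $\alpha$, with a power saving, in a family of fixed degree. The precise results follow.

\subsection{The family}

\subsubsection{Poincar\'e series}
Fix $n\geq5$. Let $\bA$ be the ring of adeles of $\Q$. Let $G=\GL_n$, let $N$ be the upper unipotent subgroup, and let $\psi$ be the standard generic character of $N(\Q)\backslash N(\bA)$. Write $Z_+\simeq\R_{>0}$ for the group of positive scalars in $G(\R)$, and set $[G]=Z_+G(\Q)\backslash G(\bA)$.

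We fix a function $f^\circ=\otimes_vf_v\in C_c^\infty(Z_+N(\bA)\backslash G(\bA),\psi)$ of $L^2$-norm $1$ such that
\begin{itemize}
\item $f_\infty$ is right invariant by $\mathrm{O}(n)$;
\item $f_2$ is the restriction to $\{|\det g|=1\}$ of a Whittaker function of a supercuspidal representation of $G(\Q_2)$, whose conductor we denote by $2^a$;
\item for $p$ odd, $f_p$ is right $G(\Z_p)$-invariant, is supported on $N(\Q_p)G(\Z_p)$, and $f_p(1)=1$.
\end{itemize}
Let $q$ be a large prime and let $e_n=(0,\dots,0,1)$. Set
\[
f(g)=(q^n-1)^{1/2}f^\circ(g)\,1_{e_n+q\Z_q^n}(e_ng_q),\qquad \cP f(g)=\sum_{\gamma\in N(\Q)\backslash G(\Q)}f(\gamma g).
\]

\subsubsection{Harmonic weights}
For a cuspidal representation $\pi\subset L^2([G])$ we put
\[
w(\pi)=\sum_\varphi\Big|\int_{[G]}\cP f(g)\varphi(g)\rd g\Big|^2,\qquad \bE[\,\cdot\,]=\sum_\pi w(\pi)(\,\cdot\,),
\]
where $\varphi$ runs over an orthonormal basis of $\pi$. These are the weights of the Kuznetsov formula, and our family consists of the $\pi$ with $w(\pi)\ne0$. The total weight is $1$, and the conductor is $2^aq$ outside a set of weight $O(1/q)$ (Lemma~\ref{lem:weights}). For $\pi$ in the family, $\pi_\infty$ is spherical, with a parameter $\nu_\pi\in\C^n$ whose coordinates have sum zero. We write $\tpi$ for the contragredient and set
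\[
X_\pi(s)=(2^aq)^{-s}\prod_{j=1}^n\frac{\Gamma_\R(\frac12-s-\nu_{\pi,j})}{\Gamma_\R(\frac12+s+\nu_{\pi,j})},\qquad \cX(s,s')=\bE\big[X_\pi(s)X_{\tpi}(s')\big].
\]

By \emph{GRH} we mean the Riemann hypothesis for the standard $L$-functions of the unitary cuspidal representations of $\GL_k(\bA)$, $1\le k\leq n$. We do not assume the Ramanujan conjecture. Throughout, $c=1/(4n^2+4)$.

\subsection{The ratios conjecture}

Let $\zeta_*$ be the Riemann zeta function without its Euler factors at $2$ and $q$. Define
\begin{equation}\label{eq:R}
R(s,s';z,z')=\frac{\zeta_*(1+s+s')\zeta_*(1+z+z')}{\zeta_*(1+s+z')\zeta_*(1+s'+z)}\prod_{p\nmid2q}\Big(1-\frac{(xx')^n(y-x)(y'-x')}{(1-xy')(1-x'y)}\Big),
\end{equation}
where $x,x',y,y'$ stand for $p^{-1/2-z},p^{-1/2-z'},p^{-1/2-s},p^{-1/2-s'}$. The recipe of \cite{CFZ} predicts that the average of $L(\frac12+s,\pi)L(\frac12+s',\tpi)/\big(L(\frac12+z,\pi)L(\frac12+z',\tpi)\big)$ is close to
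\[
\cR(s,s';z,z')=R(s,s';z,z')+\cX(s,s')R(-s',-s;z,z').
\]
The poles of the two terms along $s+s'=0$ cancel, because $\cX(s,-s)=1$.

We call \emph{weight} a smooth function $V$ on $\R_{>0}$ which vanishes on $[2,\infty)$ and for which all the norms $\norm{V}_B=\max_{j\leq B}\sup_y|(y\partial_y)^jV(y)|$ are finite. Its Mellin transform $\widetilde V(z)$ is defined for $\Re z>0$. Let $\mu_\pi(d)$ be the Dirichlet coefficients of $L(s,\pi)^{-1}$, and set
\[
M_\pi(V,D)=\sum_{(d,2q)=1}\frac{\mu_\pi(d)}{\sqrt d}V\Big(\frac dD\Big).
\]

\begin{theorem}\label{thm:ratios}
Assume GRH and let $0<\theta<n/4-1$. There exist $\delta,B>0$ such that, for all weights $V,V'$, all $1\leq D,D'\leq q^\theta$ and all $s,s'$ with $|\Re s|,|\Re s'|\leq1/\log q$, we have
\begin{multline*}
\bE\big[L(\half+s,\pi)L(\half+s',\tpi)M_\pi(V,D)M_{\tpi}(V',D')\big]\\
=\frac1{(2\pi i)^2}\int_{(c)}\int_{(c)}\widetilde V(z)\widetilde{V'}(z')D^zD'^{z'}\cR(s,s';z,z')\rd z\rd z'
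+O\big(q^{-\delta}(1+|s|+|s'|)^B\norm V_B\norm{V'}_B\big).
\end{multline*}
\end{theorem}

\subsection{Pair correlation}

Fix a non-zero real even function $\omega\in C_c^\infty(\R)$, and set $\widehat\omega(s)=\int\omega(u)e^{su}\rd u$ and $\Phi(t)=\widehat\omega(it)$. The \emph{form factor} of the family is
\[
\cF(x)=\bE\Big[\Big|\sum_\gamma\Phi(\gamma)x^{i\gamma}\Big|^2\Big],
\]
where $\frac12+i\gamma$ runs over the non-trivial zeros of $L(s,\pi)$, with multiplicity. Define
\begin{align*}
\cD(\sigma)&=\sum_{p\nmid2q}\sum_{k\geq1}\frac{\min(k,n)\log^2p}{p^{k(1+\sigma)}},\\
\cE(\sigma)&=\Big(\frac{2q}{q-1}\Big)^2\zeta_*(1+\sigma)\zeta_*(1-\sigma)\prod_{p\nmid2q}\Big(1-\frac{p^{1-n(1+\sigma)}(p^\sigma-2+p^{-\sigma})}{(p-1)^2}\Big).
\end{align*}
For $n=1$, the factors of the last product are those of \cite{BK}.

\begin{theorem}\label{thm:pair}
Assume GRH and let $0<\theta_0<\theta<n/4-1$. There exists $\delta>0$ such that, for $q^{\theta_0}\leq x\leq q^\theta$,
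\begin{equation}\label{eq:BK}
\cF(x)=\frac1{(2\pi i)^2}\int_{(c)}\int_{(c)}\widehat\omega(z)\widehat\omega(z')x^{z+z'}\big(\cD(z+z')+\cX(z,z')\cE(z+z')\big)\rd z\rd z'+O(q^{-\delta}).
\end{equation}
In particular, $\cF(q^\alpha)=\norm\omega_{L^2}^2\min(\alpha,1)\log q+O(1)$ for $\theta_0\leq\alpha\leq\theta$.
\end{theorem}

Let $\cN=\bE[\sum_\gamma\Phi(\gamma)^2]$ be the weighted number of zeros. The arguments of \cite{Mo} now give the following.

\begin{coro}\label{cor:zeros}
Assume GRH and let $n\geq8$.
\begin{enumerate}
\item If $h$ is continuous and integrable and $\widehat h(\alpha)=\int h(y)e^{-2\pi i\alpha y}\rd y$ has compact support in $\{|\alpha|<n/4-1\}$, then
\[
\lim_{q\to\infty}\frac1\cN\bE\Big[\sum_{\gamma,\gamma'}\Phi(\gamma)\Phi(\gamma')h\Big((\gamma-\gamma')\frac{\log q}{2\pi}\Big)\Big]=h(0)+\int_\R h(y)\Big(1-\Big(\frac{\sin\pi y}{\pi y}\Big)^2\Big)\rd y.
\]
\item If $\Phi\geq0$, the simple zeros contribute at least $\big(1-\frac{16}{3(n-4)^2}-o(1)\big)\cN$ to $\cN$.
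\item If $\Phi\geq0$, the average of $\sum\Phi(\gamma)\Phi(\gamma')$ over the pairs with $0<|\gamma-\gamma'|\leq C/(n\log q)$ is $\gg\cN$. Here $C$ is an absolute constant.
\end{enumerate}
\end{coro}

\begin{remark}
The range in (1) exceeds $(-2,2)$ as soon as $n\geq13$. It is bounded for each $n$, so we do not obtain Montgomery's conjecture for all $\alpha$ in a single family. All our averages carry the harmonic weights.
\end{remark}

\subsection{Strategy of the proof}

\subsubsection{Off-diagonal terms and short vectors}
We form the Poincar\'e series in two steps, through the mirabolic subgroup, as in the Rankin--Selberg method of \cite{JS}. The first step is an isometry. The second is a sum over the vectors of a lattice in one class modulo $q$. Off-diagonal terms therefore only come from lattices with a very short vector.

\subsubsection{An amplification argument}
It remains to bound the mass which a Hecke polynomial puts on these lattices. For this we sum the same function over an auxiliary class of much smaller modulus. In the presence of a short vector, this sum has many terms and they add up coherently. On the other hand, GRH bounds a M\"obius polynomial on the entire generic spectrum, Eisenstein series included. Comparing the two facts shows that the mass is small.

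\subsubsection{The functional equation}
The resulting orthogonality relation requires only one of the two polynomials to have small mass. We write each $L$-value as a sum of length $q^{1/2}$ plus a remainder. In the product of the two remainders the root number cancels, and all the other products contain a short sum. Comparison with a short approximation was used in \cite{GGOS} to bound Montgomery's function from below.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} contains background on $L$-functions, Hecke operators and lattices. The mass estimate is proved in Section~\ref{sec:mass}, and the orthogonality relation in Section~\ref{sec:orth}. Section~\ref{sec:proofs} derives Theorems~\ref{thm:ratios} and~\ref{thm:pair} and Corollary~\ref{cor:zeros}.

\section{Preliminaries on $L$-functions, Hecke operators and lattices}\label{sec:prelim}

GRH is assumed from now on. The letter $\varepsilon$ denotes a small positive number, chosen after all the other exponents. The constants $\delta,B>0$ may change from line to line. Implied constants may depend on $n,f^\circ,\omega,\varepsilon$ and on the fixed exponents, but the constants in exponents $O(1)$ and $O(\varepsilon)$ do not depend on $\varepsilon$. A quantity is \emph{negligible} if it is $O_J(q^{-J})$ for all $J$. We write $\rR$ for right translation. Discrete groups have the counting measure, and $N(\Q)\backslash N(\bA)$ has volume~$1$.

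\subsection{$L$-functions}

Let $\Pi$ be an isobaric sum of unitary cuspidal representations, of total degree $n$ and analytic conductor $C(\Pi)$. By Littlewood's argument (the Borel--Carath\'eodory and three circles theorems, see \cite[\S5.7]{IK}), GRH gives
\begin{equation}\label{eq:littlewood}
L(\half+s,\Pi)^{-1}\ll\big(C(\Pi)(1+|s|)\big)^\varepsilon,\qquad\Re s\geq\varepsilon.
\end{equation}
This uses only the bound $p^{1/2}$ for the local roots. By the same bound, removing the Euler factors at the prime divisors of an integer of size $q^{O(1)}$ costs a factor $O(q^\varepsilon)$.

For $\pi$ in the family, set $|\pi|=1+|\nu_\pi|$. The same argument and the functional equation give
\begin{equation}\label{eq:lindelof}
L(\half+s,\pi)\ll\big(q|\pi|(1+|s|)\big)^{O(\varepsilon)},\qquad\Re s\geq-2\varepsilon.
\end{equation}
By \cite{LRS} and \cite[Appendix]{RS}, we have $|\Re\nu_{\pi,j}|\leq\frac12-4c$, and the local roots at $q$ have modulus at most $q^{1/2-4c}$. Therefore
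\begin{align}
L(\half+s,\pi_q)^{\pm1}&=1+O(q^{-3c}),&&\Re s\geq-c,\label{eq:qfactor}\\
X_\pi(s)&\ll_Jq^{-\Re s}\big(|\pi|(1+|s|)\big)^{O(J)},&&-J\leq\Re s\leq3c,\label{eq:X}
\end{align}
for $J\geq1$, and $X_\pi$ is holomorphic in this strip.

\subsection{Hecke operators}

\subsubsection{Hecke polynomials}
Let $\cH$ be the restricted tensor product, over $p\nmid2q$, of the rings of symmetric polynomials in $n$ variables. An element $A\in\cH$ can be evaluated at the Satake parameters of $\pi$, which gives $A(\pi)$. It is also a class function on $\prod_p\U(n)$, and we equip $\cH$ with the inner product $\langle\cdot,\cdot\rangle$ given by the Haar probability measure.

For $m,d$ prime to $2q$, we define $\lambda(m),\mu(d)\in\cH$ multiplicatively: $\lambda(p^j)$ is the complete symmetric polynomial of degree $j$, and $(-1)^j\mu(p^j)$ is the elementary one. Their values are the coefficients of $L(s,\pi)$ and $L(s,\pi)^{-1}$. \emph{All sums over $m$ and $d$ are henceforth restricted to integers prime to $2q$.} For weights $V,W$, set
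\[
M(V,D)=\sum_d\frac{\mu(d)}{\sqrt d}V\Big(\frac dD\Big),\qquad L(W,E)=\sum_m\frac{\lambda(m)}{\sqrt m}W\Big(\frac mE\Big).
\]

\begin{lemma}\label{lem:haar}
If $s,s',z,z'$ have positive real parts, then
\[
\sum_{d,m,d',m'}\frac{\langle\mu(d)\lambda(m),\mu(d')\lambda(m')\rangle}{d^{1/2+z}m^{1/2+s}d'^{1/2+z'}m'^{1/2+s'}}=R(s,s';z,z'),
\]
and the series converges absolutely.
\end{lemma}

\begin{proof}
By Pieri's rule, $\pm\mu(p^i)\lambda(p^j)$ is a sum of at most two Schur polynomials. Hence the inner product vanishes unless $dm=d'm'$, and is $O((dm)^\varepsilon)$. This gives the convergence. The same rule expresses the local generating function in terms of the Schur polynomials of hooks:
\[
\frac{\det(1-xu)}{\det(1-yu)}=1+(y-x)\sum_{i\geq0}\sum_{j=0}^{n-1}y^i(-x)^j\mathsf s_{(i+1,1^j)}(u),\qquad u\in\U(n).
\]
By orthonormality, the Euler factor of our series is
\[
1+\frac{(y-x)(y'-x')(1-(xx')^n)}{(1-xx')(1-yy')}.
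\]
It agrees with \eqref{eq:R}, since $(1-xx')(1-yy')+(y-x)(y'-x')=(1-xy')(1-x'y)$.
\end{proof}

Let $A=M(V,D)L(W,E)$ with $D,E\leq q^{O(1)}$. Mellin inversion, Lemma~\ref{lem:haar}, \eqref{eq:littlewood} and \eqref{eq:lindelof} give
\begin{equation}\label{eq:size}
\norm A\ll q^{O(\varepsilon)}\norm V_B\norm W_B,\qquad A(\pi)\ll(q|\pi|)^{O(\varepsilon)}\norm V_B\norm W_B.
\end{equation}

\subsubsection{Action on Whittaker functions}
Let $t_A$ be the spherical Hecke function with Satake transform $A$, and set $T_A\xi(g)=\int t_A(x)\xi(gx^{-1})\rd x$. Then $\int(T_A\cP f)\varphi=A(\pi)\int(\cP f)\varphi$ for $\varphi\in\pi$ unramified outside $2q$. The function $t_{\mu(d)\lambda(m)}$ is supported on integral matrices whose cokernel has order $dm$ and is killed by $m\prod_{p\mid d}p$. Its $L^1$-norm is $(dm)^{O(1)}$.

Pair $T_Af_p$ with the unramified Whittaker functions and use Shintani's formula \cite{Sh}. It shows that the Schur polynomial of a partition $\tau$ sends $f_p$ to a function of the same norm supported on $N(\Q_p)p^\tau G(\Z_p)$. It follows that
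\begin{equation}\label{eq:isom}
\langle T_Af,\rR(g_0)T_{A'}f\rangle=\langle f,\rR(g_0)f\rangle\langle A,A'\rangle,\qquad g_0\in G(\R),
\end{equation}
and likewise for $f^\circ$.

\subsection{The mirabolic subgroup}

Let $P\subset G$ be the stabilizer of the row vector $e_n$, and set $\cY=Z_+P(\Q)\backslash G(\bA)$. We have $\cP=\cS\circ\cU$, where
\[
\cU\xi(g)=\sum_{\gamma\in N(\Q)\backslash P(\Q)}\xi(\gamma g),\qquad\cS F(g)=\sum_{\gamma\in P(\Q)\backslash G(\Q)}F(\gamma g).
\]
The second sum is indexed by the non-zero vectors $e_n\gamma\in\Q^n$. The following lemma is classical.

\begin{lemma}\label{lem:mirabolic}
The map $\cU$ is an isometry on $C_c^\infty(N(\bA)\backslash G(\bA),\psi)$, and also modulo $Z_+$. The constant term of $\cU\xi$ vanishes along the unipotent radical of the stabilizer of any proper subspace of $\Q^n$ containing $e_n$.
\end{lemma}

\begin{proof}
Decompose $P(\Q)$ into double cosets $N(\Q)\gamma N(\Q)$, with $\gamma\in\GL_{n-1}(\Q)$ monomial. Such a coset contributes to the Whittaker coefficient of $\cU\xi$ only if conjugation by $\gamma$ preserves $\psi$ on $N\cap\gamma^{-1}N\gamma$. Looking at the columns from last to first, we find $\gamma=1$. So the Whittaker coefficient of $\cU\xi$ is $\xi$, and the first assertion follows by unfolding.

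For the second one, we conjugate by $P(\Q)$ to the standard radical $N_i$ of type $(i,n-i)$. Since $\gamma$ fixes $e_n$, the group $\gamma N_i\gamma^{-1}$ contains a simple root subgroup. The character $\psi$ is non-trivial on it, so each double coset contributes zero.
\end{proof}

We set $F_A=\cU T_Af$ and $F_A^\circ=\cU T_Af^\circ$.

\subsection{Lattices}

To $g\in G(\bA)$ we attach a lattice and a vector of $\R^n$,
\[
\cL=\{xg_\infty\mid x\in\Q^n,\ xg_f\in\widehat\Z^n\},\qquad v=e_ng_\infty.
\]
The lattice depends only on $G(\Q)g$ and has covolume $|\det g|$. The vector depends only on $P(\Q)g$. Let $\ell_1\leq\dots\leq\ell_n$ be the successive minima of $\cL$. By reduction theory, $\cL$ has a basis $(b_i)$ with $|b_i|\asymp\ell_i$ whose dual basis satisfies $|b_i^*|\asymp1/\ell_i$. Let $U_i$ be the real span of $b_1,\dots,b_i$. The vectors of $\cL$ outside $U_i$ have length $\gg\ell_{i+1}$, and
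\begin{equation}\label{eq:count}
\#\{w\in\cL\mid|w|\leq\rho\}\ll\prod_i(1+\rho/\ell_i).
\end{equation}

The support of $\cU f^\circ$ is a compact subset of $\cY$ independent of $q$. On it we have $\ell_i\asymp|v|$ for all $i$, and $2^\kappa v\in\cL$ for a fixed integer $\kappa\geq1$. We take $\kappa$ so large that $f^\circ$ is invariant by the principal congruence subgroup $K(2^\kappa)\subset G(\widehat\Z)$.

Let $A=M(V,D)L(W,E)$, where $V,W$ are bounded and supported in $[\frac12,2]$ and $DE\leq q^{O(1)}$. If $F_A^\circ(g)\ne0$, then $\cL$ has a sublattice of index $\asymp DE$ with the properties above. Hence
\begin{equation}\label{eq:support}
2^\kappa v\in\cL,\qquad\ell_n\ll|v|,\qquad|\det g|\asymp|v|^n/DE.
\end{equation}
The support of $F_A^\circ$ has volume $q^{O(1)}$. All the right derivatives of $F_A^\circ$ at infinity are $\ll q^{O(1)}$, \emph{with an exponent independent of the order of the derivative}.

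\subsection{Two spectral estimates}

\begin{lemma}\label{lem:weights}
The functions $\cP T_Af$ are cuspidal. For $\pi$ in the family, $\pi_2$ is supercuspidal and the conductor of $\pi$ is $2^a$ or $2^aq$. For large $q$ we have $\bE[1]=1$ and $\bE[|\pi|^J]\ll_J1$, and the $\pi$ of conductor $2^a$ have total weight $O(1/q)$.
\end{lemma}

\begin{proof}
The function $f_2$ generates a representation in a supercuspidal Bernstein block, so its proper Jacquet modules vanish. This gives the cuspidality and the assertion on $\pi_2$. The conductor at $q$ divides $q$ by \cite{JPSS}.

If $\xi$ is supported in the support of $f^\circ$, the sum $\cS\cU\xi$ has $O(1)$ non-zero terms by \eqref{eq:count}, and so $\norm{\cP\xi}\ll\norm\xi$. If $\xi$ is supported in the support of $f$, the vectors of two such terms differ by an element of $2^{-\kappa}q\cL$ of length $\ll\ell_1$. There is then at most one term, and $\norm{\cP\xi}=\norm\xi$. We apply this to $f$ and to its images by the powers of the Casimir operator. Finally, the average of $f$ over the central subgroup $\Z_q^\times$ has norm $(q-1)^{-1/2}$, and this average does not change the weight of a $\pi$ unramified at $q$.
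\end{proof}

By the Cauchy--Schwarz inequality, the $\pi$ of conductor $2^a$ contribute $O(q^{-1/3})$ to the average of any quantity of size $q^{O(\varepsilon)}|\pi|^{O(1)}$. We will discard or restore them without comment.

\begin{lemma}\label{lem:mobius}
Let $\xi\in C_c^\infty(N(\bA)\backslash G(\bA),\psi)$ be invariant by $K(r)$, with $r\leq q^{O(1)}$. Assume that the right derivatives of order $j$ of $\cP\xi$ have norm $\ll_jq^{C(j+1)}$ in $L^2(G(\Q)\backslash G(\bA))$, for a fixed $C$. Let $M'$ be the sum of the terms of $M(V,D)$ with $(d,r)=1$, where $D\leq q^{O(1)}$ and $\norm V_B\leq1$. Then, up to a negligible term,
\[
\norm{T_{M'}\cP\xi}\ll q^{O(\varepsilon)}\norm{\cP\xi}.
\]
\end{lemma}

\begin{proof}
We use the Langlands decomposition \cite{MW95}. The inner product of $\cP\xi$ with an Eisenstein series unfolds to an integral of its Whittaker coefficient. Residual representations of general linear groups are not generic \cite{MW89}. So only the representations $\Pi$ induced from unitary cuspidal data occur. They have $K(r)$-fixed vectors, and hence arithmetic conductor at most $r^n$.

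On such a $\Pi$, with infinitesimal character $\nu$, the operator $T_{M'}$ is the scalar $M'(\widetilde\Pi)$. By Mellin inversion and \eqref{eq:littlewood}, it is $\ll(q(1+|\nu|))^{O(\varepsilon)}$. The part of the spectrum where $|\nu|>q^{C+1}$ is negligible, as one sees by applying high powers of the generators of the center of the enveloping algebra.
\end{proof}

\section{The mass of M\"obius polynomials near the cusp}\label{sec:mass}

This section is devoted to the following estimate.

\begin{prop}\label{prop:mass}
Let $A=M(V,D)L(W,E)$, where $V,W$ are supported in $[\frac12,2]$, $\norm V_B,\norm W_B\leq1$ and $\frac12\leq D,E\leq q^{O(1)}$. Let $\tau\geq q^{-O(1)}$ satisfy $\tau E(DE)^{1/n}\leq q^{-\delta_1}$ for a fixed $\delta_1>0$. Then
\[
\int_{\{g\in\cY\,\mid\,\ell_1\leq\tau|v|\}}|F_A^\circ(g)|^2\prod_{i=1}^n\Big(1+\frac{\tau|v|}{\ell_i}\Big)\rd g\ll q^{O(\varepsilon)}\tau E(DE)^{2/n}.
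\]
\end{prop}

Write $F=F_A^\circ$. Up to a constant, we may integrate over the subset $1\leq|v|\leq2$ of $P(\Q)\backslash G(\bA)$ instead of $\cY$. By \eqref{eq:support}, the product over $i$ is $q^{O(1)}$, so we may discard the points where $F$ is negligible.

We will twice use the following observation. Let $u\in G(\R)$ be unipotent with $\cL(u-1)\subset2^\kappa\cL$. Then $\gamma=g_\infty ug_\infty^{-1}$ is rational and $g_f^{-1}\gamma g_f\in K(2^\kappa)$. Therefore
\begin{equation}\label{eq:move}
F(\gamma g)=F(gu),\qquad e_n\gamma g_\infty=vu.
\end{equation}

\subsection{Decomposition of the domain}

\subsubsection{A short linear form}
Let $j$ be the largest index with $b_j^*(v)\ne0$. Suppose that $\ell_{i+1}>q^\varepsilon\ell_i$ for some $i\geq j$. For $m\leq i<l$, consider the endomorphism $Y_{lm}:x\mapsto2^\kappa b_l^*(x)b_m$, which has norm $\ll q^{-\varepsilon}$. As $v\in U_i$, the function
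\[
(t_{lm})\longmapsto F\Big(g\exp\Big(\sum t_{lm}Y_{lm}\Big)\Big)
\]
is periodic modulo $\Z^{i(n-i)}$ by \eqref{eq:move}. It has mean zero by Lemma~\ref{lem:mirabolic} and strong approximation. Its derivatives of order $J$ are $\ll_Jq^{O(1)-J\varepsilon}$. Its Fourier expansion then shows that $F(g)$ is negligible.

We may thus assume that $\ell_j\geq q^{-n\varepsilon}\ell_n$. By \eqref{eq:support}, this gives
\[
\ell_j\gg1/T,\qquad T:=q^{n\varepsilon}(DE)^{1/n}.
\]
Let $\beta=\pm2^\kappa b_j^*$, with the sign chosen so that $r:=\beta(v)$ is positive. Then $|\beta|\ll T$, and $r$ is an integer with $r\ll T$.

\subsubsection{A gap between the minima}
Among the $n+1$ numbers $H=ETq^{2i\varepsilon}$, $1\leq i\leq n+1$, there is one such that no successive minimum lies in $(q^{-\varepsilon}/H,q^\varepsilon/H)$. Let $k$ be the number of minima below this interval, and set
\[
U=U_k,\qquad\Theta=\prod_{i\leq k}(H\ell_i)^{-1}.
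\]
Note that $\Theta$ depends only on $\cL$ and $H$. We have $\ell_1\leq2\tau$ and $\tau H\leq q^{-\delta_1+O(\varepsilon)}$, so $k\geq1$. As $\ell_j\gg1/T$, we have $j>k$, so that $\beta$ vanishes on $U$. Moreover
\[
\prod_{i=1}^n\Big(1+\frac{\tau|v|}{\ell_i}\Big)\ll\Theta\prod_{i\leq k}(H\ell_i+2\tau H)\ll\tau H\Theta.
\]

Let $\cG(H,r)$ be the set of the remaining points of the support of $F$ which give rise to a given pair $(H,r)$. There are $O(T)$ pairs, and $\tau HT\ll q^{O(\varepsilon)}\tau E(DE)^{2/n}$. Proposition~\ref{prop:mass} is therefore reduced to the bound
\begin{equation}\label{eq:goal}
\int_{\cG(H,r)}\Theta\,|F|^2\ll q^{O(\varepsilon)}.
\end{equation}

\subsection{Auxiliary Poincar\'e series}

Fix $(H,r)$ and put $X=H/r$, so that $X\gg q^{2\varepsilon}$. Let $\chi\geq0$ be a smooth radial function on $\R^n$, supported in the unit ball, with $\chi(0)>0$. For $y\in\R^n$ with $\frac12\leq|y|\leq3$ and $b\in2^{-\kappa}\Z^n/r\Z^n$, set
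\[
\chi_{y,b}(g)=\chi(X(v-y))\prod_{p\mid2r}1_{b+r\Z_p^n}(e_ng_p).
\]
This function is left $P(\bA)$-invariant, so multiplication by it commutes with $\cU$.

\begin{lemma}\label{lem:coherent}
Up to a negligible term,
\[
\int_{\cG(H,r)}\Theta\,|F|^2\ll X^n\int\sum_b\norm{\cS(\chi_{y,b}F)}^2\rd y,
\]
where the norm is that of $L^2(G(\Q)\backslash G(\bA))$.
\end{lemma}

\begin{proof}
Let $g\in\cG(H,r)$, let $b$ be the class of $e_ng_f$, and let $y=v+y'/X$ with $|y'|\leq1$. The vectors which contribute to $\cS(\chi_{y,b}F)(g)$ are of the form $v+rw$ with $w\in\cL$ and $|w|\leq2/H$. Indeed, the condition at $p\mid2r$ comes from $\chi_{y,b}$, and at the other primes from \eqref{eq:support}. By the choice of $H$, all these $w$ lie in $U$.

For $w\in U$, let $u_w$ be the unipotent map $x\mapsto x+\beta(x)w$. It sends $v$ to $v+rw$. By \eqref{eq:move},
\[
\cS(\chi_{y,b}F)(g)=\sum_{w\in\cL\cap U}\chi(Hw-y')F(gu_w).
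\]
The derivatives of order $J$ of $w\mapsto F(gu_{w/H})$ are $\ll_Jq^{O(1)}(T/H)^J\ll_Jq^{O(1)-2J\varepsilon}$. We replace this function by its Taylor polynomial $p$ of degree less than $J$, for which $p(0)=F(g)$. The lattice $H(\cL\cap U)$ has a basis of vectors of length $\ll q^{-\varepsilon}$, and its covolume is $1/\Theta'$ with $\Theta'\asymp\Theta$. Poisson summation thus gives
\[
\cS(\chi_{y,b}F)(g)=\Theta'\int_U\chi(w-y')p(w)\rd w+O_J(q^{O(1)-J\varepsilon}).
\]

For $y'\in U$, the last integral is a polynomial in $y'$ whose leading part is a positive multiple of that of $p$. Hence its $L^2$-norm on the unit ball of $\R^n$ is a norm on the finite-dimensional space of the possible $p$. This norm dominates $|p(0)|$, uniformly in $U$ because $\chi$ is radial. We obtain
\[
\Theta^2|F(g)|^2\ll_JX^n\int_{|y-v|\leq1/X}|\cS(\chi_{y,b}F)(g)|^2\rd y+q^{O(1)-J\varepsilon}.
\]

Now sum over the $\gamma\in P(\Q)\backslash G(\Q)$ such that $\gamma g\in\cG(H,r)$. The vectors which use a given pair $(y,b)$ differ by elements $rw$ with $w\in\cL$ and $|w|\leq2/H$. There are $O(\Theta)$ of them by \eqref{eq:count}. It remains to divide by $\Theta$, to integrate over $G(\Q)\backslash G(\bA)$ and to take $J$ large.
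\end{proof}

\subsection{End of the proof}

In $M(V,D)$, write $d=d_1d_2$ with $d_1\mid r^\infty$ and $(d_2,r)=1$. As $\mu(p^i)=0$ for $i>n$, only $O(q^\varepsilon)$ values of $d_1$ occur. This expresses $A$ as a sum of $O(q^\varepsilon)$ products $M'A_1$. Here $M'$ is the part of $M(V,D/d_1)$ prime to $r$, and
\[
A_1=d_1^{-1/2}\mu(d_1)L(W,E).
\]
We have $\norm{A_1}\ll q^\varepsilon$, since the $\lambda(m)$ are orthonormal and $|\mu(p^i)|\leq2^n$ on $\U(n)$. The operator $T_{M'}$ only involves primes $p\nmid2r$, so
\[
\cS(\chi_{y,b}F^\circ_{M'A_1})=T_{M'}\cP\xi,\qquad\xi=\chi_{y,b}T_{A_1}f^\circ.
\]

On the support of $F^\circ_{A_1}$, there is an integer $m\leq2E$ such that $rm\cL$ is contained in a lattice whose minima are $\asymp|v|$. Hence $\ell_1\gg1/(rE)\gg q^{2\varepsilon}/H$ on the support of $\cU\xi$. On the other hand, two distinct terms of $\cS\cU\xi$ would produce a non-zero vector of $\cL$ of length at most $2/H$. So there is at most one term, and $\norm{\cP\xi}=\norm\xi$. The same holds for the derivatives of $\xi$.

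Lemma~\ref{lem:mobius} therefore applies, with level $2^\kappa r$. Up to a negligible term, it gives
\[
X^n\int\sum_b\norm{\cS(\chi_{y,b}F^\circ_{M'A_1})}^2\rd y\ll q^{O(\varepsilon)}X^n\int\sum_b\norm{\chi_{y,b}T_{A_1}f^\circ}^2\rd y\ll q^{O(\varepsilon)}\norm{A_1}^2,
\]
where the last step uses \eqref{eq:isom}. Together with Lemma~\ref{lem:coherent}, this proves \eqref{eq:goal}, and hence Proposition~\ref{prop:mass}.\qed

\section{An orthogonality relation}\label{sec:orth}

We now turn the mass estimate into a mean value theorem. Fix $0<\theta<n/4-1$, and choose $\eta>0$ such that
\[
\delta_1:=\frac12-2\eta-\frac{2(\theta+1+\eta)}n>0.
\]
Let $\Xi$ be a symmetric holomorphic function on
\[
\Big\{\nu\in\C^n\ \Big|\ \sum_j\nu_j=0,\ |\Re\nu_j|<\half-2c\Big\}
\]
such that $|\Xi(\nu)|\leq(1+|\nu|)^{B_0}$ for a fixed $B_0$. It will carry the gamma factors.

\begin{prop}\label{prop:orth}
Let $A=M(V,D)L(W,E)$ and $A'=M(V',D')L(W',E')$, where
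\[
D,D'\leq q^\theta,\qquad E\leq q^{1/2+\eta},\qquad E'\leq q^{1+\eta},
\]
and the four weights satisfy $\norm\cdot_B\leq1$. Then
\[
\bE\big[\Xi(\nu_\pi)A(\pi)\overline{A'(\pi)}\big]=\bE[\Xi(\nu_\pi)]\,\langle A,A'\rangle+O(q^{-\delta}).
\]
\end{prop}

\subsection{The geometric side}

\begin{lemma}\label{lem:geom}
Let $g_0\in G(\R)$ with $|\det g_0|=1$ and $\norm{g_0^{\pm1}}\leq q^{\eta/2}$. Then
\[
\langle\cP T_Af,\rR(g_0)\cP T_{A'}f\rangle=\langle f,\rR(g_0)f\rangle\langle A,A'\rangle+O(q^{-\delta_1/3}).
\]
\end{lemma}

\begin{proof}
By a dyadic partition of unity, we may assume that the weights are supported in $[\frac12,2]$. Set $F'=\rR(g_0)F_{A'}$, $Q=q^{\theta+1+\eta}$ and $\rho=q^{\eta-1}Q^{1/n}$. We normalize $|\det g|=1$ and let $\cB$ be the set where $\ell_1\leq\rho$, in $[G]$ or in $\cY$.

By \eqref{eq:support}, the vectors which contribute to $\cS F_A(g)$ or $\cS F'(g)$ have length $\ll q^{\eta/2}Q^{1/n}$. Any two of them differ by an element of $2^{-\kappa}q\cL$. Outside $\cB$ there is therefore at most one such vector, and $\cS F_A\cdot\overline{\cS F'}=\cS(F_A\overline{F'})$. Consequently
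\[
|\langle\cS F_A,\cS F'\rangle-\langle F_A,F'\rangle|\leq\norm{\cS F_A}_{L^2(\cB)}\norm{\cS F'}+\norm{F_A}_{L^2(\cB)}\norm{F'}.
\]
Here $\norm{F'}=\norm{A'}$ and $\norm{\cS F'}^2=\bE[|A'(\pi)|^2]$ are $\ll q^{O(\varepsilon)}$ by \eqref{eq:size}. By \eqref{eq:count} and the Cauchy--Schwarz inequality, the squares of the other two norms are
\[
\ll\int_\cB|F_A|^2\prod_i(1+\rho/\ell_i)=\int_\cB|F^\circ_A|^2\prod_i(1+\rho/\ell_i).
\]
The equality is obtained by averaging over $G(\Z_q)$.

By \eqref{eq:support}, we can apply Proposition~\ref{prop:mass} with $\tau\asymp\rho(DE)^{-1/n}$. Its hypothesis holds because $\rho E\ll q^{-\delta_1}Q^{-1/n}$. It bounds the last integral by $q^{O(\varepsilon)}\rho EQ^{1/n}\ll q^{-\delta_1+O(\varepsilon)}$. We conclude by Lemma~\ref{lem:mirabolic} and \eqref{eq:isom}.
\end{proof}

\subsection{The Archimedean multiplier}

\begin{proof}[Proof of Proposition~\ref{prop:orth}]
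Let $\eta_1>0$ be small and set $\Xi_1(\nu)=\Xi(\nu)\exp(q^{-\eta_1}\sum_j\nu_j^2)$. Then $\Xi-\Xi_1\ll q^{-\eta_1}(1+|\nu|)^{B_0+2}$. Write $\Xi_1(\nu)=\int k(x)e^{\langle\nu,x\rangle}\rd x$, where $x$ runs over the real vectors whose coordinates have sum zero. Shifting the contour in the inverse transform gives
\[
k(x)e^{\langle\Re\nu,x\rangle}\ll q^{O(\eta_1)}e^{-c|x|}\qquad\text{if }|\Re\nu_j|\leq\half-4c\text{ for all }j,
\]
and similarly for any fixed derivative of $k$. We truncate $k$ smoothly and radially at $|x|=C\eta_1\log q$, with $C$ a large constant independent of $\eta_1$. This changes $\Xi_1(\nu_\pi)$ by $O(q^{-\eta_1})$.

We apply the spherical Paley--Wiener theorem and the inversion formula \cite[Chapter IV, \S7]{He} to the truncated function. They provide a bi-$\mathrm O(n)$-invariant function $\Psi$ on $\{g_0\in G(\R)\mid|\det g_0|=1\}$ with the following properties. It is supported where $\norm{g_0^{\pm1}}\leq q^{O(\eta_1)}$, we have $\norm\Psi_{L^1}\ll q^{O(\eta_1)}$, and $\rR(\Psi)$ acts on the spherical vector of $\tpi_\infty$ by
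\[
\Xi(\nu_\pi)+O(q^{-\eta_1}|\pi|^{B_0+2}).
\]
By \eqref{eq:size} and Lemmas~\ref{lem:weights} and~\ref{lem:geom}, we get for $\eta_1$ small enough
\[
\bE[\Xi A\overline{A'}]=\langle\rR(\Psi)\cP T_Af,\cP T_{A'}f\rangle+O(q^{-\delta})=\langle\rR(\Psi)f,f\rangle\langle A,A'\rangle+O(q^{-\delta}).
\]
The case $A=A'=1$ shows that $\langle\rR(\Psi)f,f\rangle=\bE[\Xi]+O(q^{-\delta})$. As $\langle A,A'\rangle\ll q^{O(\varepsilon)}$, the proposition follows.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

\subsection{The ratios conjecture}

Put $\sigma=s+s'$. Both main expressions in Theorem~\ref{thm:ratios} are holomorphic in $s'$. By the maximum principle, it is enough to treat the case where $|\sigma|\geq1/\log q$ and $|\Re s|,|\Re s'|\leq2/\log q$. We assume that $\norm V_B,\norm{V'}_B\leq1$, and abbreviate $M=M_\pi(V,D)$ and $M'=M_{\tpi}(V',D')$.

The sign $\approx$ will denote an equality up to $O(q^{-\delta}(1+|s|+|s'|)^B)$. Before averaging, we allow an extra factor $|\pi|^B$, which is harmless by Lemma~\ref{lem:weights}.

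\subsubsection{Approximate functional equations}
Let $\Omega_0$ be the Mellin transform of a smooth function supported in $[1,2]$, with $\Omega_0(0)=1$. Following a standard device (see \cite{HY}), we set $\Omega(w)=(1+w/\sigma)\Omega_0(w)$, so that $\Omega(-\sigma)=0$. For $Y\geq1$ define
\[
L_Y=\sum_m\frac{\lambda(m)(\pi)}{m^{1/2+s}}\cdot\frac1{2\pi i}\int_{(\varepsilon)}\Big(\frac Ym\Big)^w\Omega(w)\frac{\mathrm dw}w.
\]
Only the $m\leq2Y$ contribute. A prime on such a symbol means that $(\pi,s)$ is replaced by $(\tpi,s')$. Put
\[
Y=q^{1/2},\qquad Y^*=q^{1+\eta},\qquad Z=q^{1/2+\eta},
\]
and let $V_0$ be a weight equal to $1$ on $(0,1]$.

By \eqref{eq:lindelof} and \eqref{eq:qfactor}, the Euler factor at $q$ may be inserted or removed on the lines $\Re w=\pm\varepsilon$. For $\pi$ of conductor $2^aq$ we have $L(\frac12+s,\pi)=\epsilon_\pi X_\pi(s)L(\frac12-s,\tpi)$, where $\epsilon_\pi\epsilon_{\tpi}=1$. Writing $L=L(\frac12+s,\pi)$ and moving $w$ to the left, we get
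\begin{equation}\label{eq:afe}
L\approx L_{Y^*},\qquad L-L_Y\approx\epsilon_\pi L^\flat,
\end{equation}
where
\[
L^\flat=-\frac1{2\pi i}\int_{(-\varepsilon)}X_\pi(s+w)\sum_m\frac{\lambda(m)(\tpi)}{m^{1/2-s-w}}V_0\Big(\frac mZ\Big)Y^w\Omega(w)\frac{\mathrm dw}w.
\]
Indeed $Y^*/q=YZ/q=q^\eta$, so the omitted terms are small on a line far to the left, by \eqref{eq:X}. The same formulae hold for $L'=L(\frac12+s',\tpi)$. Up to powers of $|\pi|$ and $1+|s|+|s'|$, all these quantities are $\ll q^{O(\varepsilon)}$, and so are $M$ and $M'$. Hence
\begin{equation}\label{eq:four}
\bE[LL'MM']\approx\bE\big[(L_YL'_{Y^*}+L_{Y^*}L'_Y-L_YL'_Y+L^\flat L'^\flat)MM'\big].
\end{equation}

\subsubsection{Application of the orthogonality relation}
A factor $m^{-u}$ with $\Re u=O(\varepsilon)$ can be absorbed in the weight of $L(W,E)$ at the cost of $q^{O(\varepsilon)}(1+|u|)^B$. Proposition~\ref{prop:orth} therefore applies with $\Xi=1$ to the first three terms of \eqref{eq:four}, after complex conjugation for the second one.

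For the fourth term we apply it for each $(w,w')$. We group $M$ with the sum over $m$ in $L'^\flat$, and $M'$ with the sum over $m$ in $L^\flat$. We take $\Xi(\nu_\pi)=X_\pi(s+w)X_{\tpi}(s'+w')$, which satisfies our assumptions after division by $q^{O(\varepsilon)}(2+|s+w|+|s'+w'|)^{O(1)}$. The factor $\bE[\Xi]$ is $\cX(s+w,s'+w')$.

In the resulting main term, the two cutoffs $V_0$ can be removed by moving $w$, and then $w'$, far to the left. This is legitimate because $\langle\mu(d)\lambda(m),\mu(d')\lambda(m')\rangle$ is $O((dm)^\varepsilon)$ and vanishes unless $dm=d'm'$.

We now use Mellin inversion and Lemma~\ref{lem:haar}. We find that \eqref{eq:four} is
\[
\approx\frac1{(2\pi i)^2}\int_{(\varepsilon)}\int_{(\varepsilon)}\widetilde V(z)\widetilde{V'}(z')D^zD'^{z'}\big(I(Y,Y^*)+I(Y^*,Y)-I(Y,Y)+I^\flat\big)\rd z\rd z',
\]
where, dropping $z$ and $z'$ from the notation,
\begin{align*}
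I(Y_1,Y_2)&=\frac1{(2\pi i)^2}\int_{(\varepsilon)}\int_{(\varepsilon)}R(s+w,s'+w')Y_1^wY_2^{w'}\Omega(w)\Omega(w')\frac{\mathrm dw\,\mathrm dw'}{ww'},\\
I^\flat&=\frac1{(2\pi i)^2}\int_{(-\varepsilon)}\int_{(-\varepsilon)}\cX(s+w,s'+w')R(-s'-w',-s-w)Y^{w+w'}\Omega(w)\Omega(w')\frac{\mathrm dw\,\mathrm dw'}{ww'}.
\end{align*}

\subsubsection{Residues}
By the Riemann hypothesis for $\zeta$, the function $R^*(u,u')=(u+u')R(u,u')$ is holomorphic for $|\Re u|,|\Re u'|\leq3c$. It has polynomial growth there in all four variables. Set
\[
J(t)=\frac1{2\pi i}\int_{(\varepsilon)}R^*(s+w,-s-w)\,t^w\frac{\Omega(w)\Omega(-\sigma-w)}{w(-\sigma-w)}\rd w.
\]
Since $\Omega(-\sigma)=0$, the integrand is holomorphic for $|\Re w|\leq c$. The errors below carry a power of $1+|z|+|z'|$, which is absorbed by $\widetilde V$ and $\widetilde{V'}$.

In $I(Y,Y_2)$, with $Y_2\in\{Y,Y^*\}$, we move $w'$ to the line $\Re w'=-c$. The pole at $w'=-\sigma-w$ gives $Y_2^{-\sigma}J(Y/Y_2)$. In the residue at $w'=0$ we move $w$ to $\Re w=-c$, and cross only the pole at $w=0$. Thus
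\[
I(Y,Y_2)\approx R(s,s')+Y_2^{-\sigma}J(Y/Y_2).
\]
Moving $w$ to $\Re w=c$ shows that $J(Y/Y^*)\approx0$. So $I(Y,Y^*)\approx R(s,s')$, and by symmetry $I(Y^*,Y)\approx R(s,s')$.

In $I^\flat$ we move $w'$, and then $w$, to the right, up to the real part $c$. By \eqref{eq:X}, each shift saves $(q/Y)^{c}$. Since $\cX(u,-u)=1$, the residue of $\cX(s+w,s'+w')R(-s'-w',-s-w)$ at $w'=-\sigma-w$ is $-R^*(s+w,-s-w)$. We obtain
\[
I^\flat\approx\cX(s,s')R(-s',-s)+Y^{-\sigma}J(1).
\]
The two terms $Y^{-\sigma}J(1)$ cancel, and the sum of the four integrals is $\approx\cR(s,s';z,z')$. Finally we move $z$ and $z'$ to the real part $c$, which crosses no pole. This proves Theorem~\ref{thm:ratios}.\qed

\subsection{The form factor}

\subsubsection{The explicit formula}
Let $\Lambda_\pi(m)$ be the coefficients of $-\partial_s\log L(s,\pi)$, and let $q_\pi$ be the conductor of $\pi$. For $1\leq x\leq q^\theta$, set
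\[
S(x)=\sum_m\frac{\Lambda_\pi(m)}{\sqrt m}\,\omega\Big(\log\frac mx\Big).
\]
The explicit formula \cite[Proposition 2.1]{RS} gives
\begin{equation}\label{eq:explicit}
\sum_\gamma\Phi(\gamma)x^{i\gamma}=\omega(\log x)\log q_\pi-S(x)+O\big(x^{-c}|\pi|+q^{-c}\big).
\end{equation}
Here the integral of the gamma factors is bounded by shifting its contour by $c$, the dual sum over primes is empty unless $x\ll1$, and the powers of $q$ contribute $O(q^{-c})$.

\subsubsection{The mean square of the sum over primes}
Let $D=xq^{\eta_2}$, where $\eta_2>0$ and $\theta+\eta_2<n/4-1$. For large $q$, the cutoff $V_0(d/D)$ equals $1$ on the divisors of the integers which occur in $S(x)$. By \eqref{eq:qfactor}, it follows that
\[
S(x)=-\frac1{2\pi i}\int_{(0)}\widehat\omega(s)x^s\,\partial_sL(\half+s,\pi)\sum_d\frac{\mu_\pi(d)}{d^{1/2+s}}V_0\Big(\frac dD\Big)\rd s+O(q^{-c}|\pi|).
\]
We differentiate Theorem~\ref{thm:ratios} in $s$ and $s'$ by Cauchy's formula, the weights being kept fixed. We apply the result with exponent $\theta+\eta_2$ to the weights $y^{-s}V_0(y)$ and $y^{-s'}V_0(y)$. Up to $O(q^{-\delta})$, the average $\bE[|S(x)|^2]$ is then
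\[
\frac1{(2\pi i)^4}\int\widehat\omega(s)\widehat\omega(s')\Big(\frac xD\Big)^{s+s'}\widetilde V_0(z-s)\widetilde V_0(z'-s')D^{z+z'}\,\partial_s\partial_{s'}\cR(s,s';z,z')\rd s\rd s'\rd z\rd z',
\]
on the lines $\Re s=\Re s'=0$ and $\Re z=\Re z'=\varepsilon$. The only pole of $\widetilde V_0$ is at $0$, and it is simple with residue $1$. We move $s$, and then $s'$, to the real part $c$. The shifted integrals are $\ll q^{-c\eta_2+O(\varepsilon)}$, and we are left with the residue at $(s,s')=(z,z')$.

The Euler factor computed in Lemma~\ref{lem:haar} shows that $\partial_s\partial_{s'}R(s,s';z,z')$ equals $\cD(z+z')$ at this point. The function $R(-s',-s;z,z')$ contains the factors $\zeta_*(1-s+z)^{-1}$ and $\zeta_*(1-s'+z')^{-1}$, which both vanish there. So both derivatives fall on them, and the second term of $\cR$ gives $\cX(z,z')\cE(z+z')$. Hence $\bE[|S(x)|^2]$ equals the right-hand side of \eqref{eq:BK} for all $1\leq x\leq q^\theta$.

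\subsubsection{The main term}
In this integral, move $z$ to $z=it$ and write $z'=\sigma-it$. In the strip $|\Re\sigma|\leq c$, the functions $\cD(\sigma)-\sigma^{-2}$ and $\cE(\sigma)+\sigma^{-2}$ are holomorphic and of polynomial growth, uniformly in $q$. The same holds for $q^\sigma\cX(it,\sigma-it)$, which equals $1$ at $\sigma=0$.

Moving to $\Re\sigma=-c$, we find that $\cD$ contributes
\[
\frac{\log x}{2\pi}\int_\R\Phi(t)^2\rd t+O(1)=\norm\omega^2_{L^2}\log x+O(1).
\]
If $x\geq q$, the same shift shows that $\cX\cE$ contributes $-\norm\omega^2_{L^2}\log(x/q)+O(1)$. If $x\leq q$, this term is $O(1)$ on the line $\Re\sigma=c$. Therefore
\begin{equation}\label{eq:S}
\bE[|S(x)|^2]=\norm\omega^2_{L^2}\min(\log x,\log q)+O(1),\qquad1\leq x\leq q^\theta.
\end{equation}
For $x\geq q^{\theta_0}$, \eqref{eq:explicit} and \eqref{eq:S} give $\cF(x)=\bE[|S(x)|^2]+O(q^{-\delta})$. This proves Theorem~\ref{thm:pair}.\qed

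\subsection{Simple zeros and small gaps}

\begin{proof}[Proof of Corollary~\ref{cor:zeros}]
The explicit formula for $\omega*\omega$ at $x=1$ gives $\cN=\norm\omega^2_{L^2}\log q+O(1)$. We have $\cF(1/x)=\cF(x)$, and $S(x)\ll1$ when $x\geq1$ and $\omega(\log x)\neq0$. So \eqref{eq:explicit} and \eqref{eq:S} give, uniformly for $|\alpha|\leq\theta$,
\[
\cF(q^\alpha)=\omega(\alpha\log q)^2\log^2q+\norm\omega^2_{L^2}\min(|\alpha|,1)\log q+O\big(|\omega(\alpha\log q)|\log q+\sqrt{\log q}\big).
\]
The average in (1) is $\int\widehat h(\alpha)\cF(q^\alpha)\rd\alpha$. After division by $\cN$, it tends to $\widehat h(0)+\int\widehat h(\alpha)\min(|\alpha|,1)\rd\alpha$. By Parseval's formula, this is the stated limit.

For (2), take $h(y)=(\sin(\pi\theta y)/(\pi\theta y))^2$ and let $\theta$ tend to $\theta_1=n/4-1\geq1$. The limit in (1) tends to $1+1/(3\theta_1^2)$. Let $m_\gamma$ be the multiplicity of $\gamma$. All the terms are non-negative, so
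\[
\bE\Big[\sum_\gamma m_\gamma\Phi(\gamma)^2\Big]\leq\Big(1+\frac1{3\theta_1^2}+o(1)\Big)\cN.
\]
We conclude by the inequality $1_{m_\gamma=1}\geq2-m_\gamma$.

For (3), fix a non-zero real Schwartz function $\phi$ such that $\widehat\phi$ has compact support in $(-\frac12,\frac12)$, and take $h(y)=y^2(t^2-y^2)\phi(\theta_1y)^2$. We have $h(0)=0$ and $1-(\sin\pi y/\pi y)^2\asymp\min(y^2,1)$. The limit in (1) is thus at least $c_1t^2\theta_1^{-5}-c_2\theta_1^{-7}$, for absolute constants $c_1,c_2>0$. It is positive when $t$ is a large absolute multiple of $1/\theta_1$. As $h$ is bounded and is positive only for $0<|y|<t$, the assertion follows.
\end{proof}

\end{document}
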